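\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NC}{\textsf{NC}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\huge Vizing's Theorem Is in NC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a \textit{deterministic} parallel algorithm that colors the edges of any simple graph of maximum degree $\Delta$ with $\Delta+1$ colors, in polylogarithmic depth and polynomial work. Whether this is possible has been open since the work of Karloff and Shmoys~[J.~Algorithms'87]. Published algorithms with $\Delta+1$ colors have polynomial depth when $\Delta$ is unrestricted, and those with polylogarithmic depth use $\Delta+O(\sqrt{\Delta\log n})$ colors.

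The algorithm cuts the graph into regular bipartite pieces. This requires bipartitions whose imbalance is below one vertex per $\Delta$ vertices, whereas a random bipartition is off by about $\sqrt\Delta$. We close this gap by adapting the repeated square-root downsampling with short seeds that Giliberti and Parsaeian~[DISC'24] developed for ruling sets. The recent \NC\ algorithm for bipartite matching serves as a subroutine.
\end{abstract}

\section{Introduction}
An edge coloring of a simple $n$-vertex graph $G=(V,E)$ gives different colors to any two edges that share an endpoint. If $G$ has maximum degree $\Delta$, then $\Delta$ colors are necessary, and $\Delta+1$ are sufficient by Vizing's theorem \cite{Viz64}. Deciding between the two values is NP-complete \cite{Hol81}, so $\Delta+1$ is the natural target for algorithms. Vizing's proof colors one edge at a time, and each edge may force a long path to be recolored. This paper shows that the problem can nevertheless be solved in parallel, without randomness.

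\subparagraph{Parallel Model}
We use the PRAM. A problem is in \NC\ if a deterministic algorithm solves it with $\poly(n)$ work and $\poly(\log n)$ depth.

\subparagraph{Coloring with $\Delta+1$ Colors}
Bipartite graphs can be colored with $\Delta$ colors in \NC\ \cite{LPV81}. For general graphs, \cite{KS87} obtained $\Delta+1$ colors in depth $\poly(\Delta,\log n)$. This was improved by \cite{LSH96}, then to $O(\Delta^4\log^4 n)$ by \cite{EK26}, and a more efficient algorithm appears in \cite{FM26}. Very recently, \cite{GHY26} reached sublinear, though still polynomial, depth for unrestricted $\Delta$. Membership in \NC\ is Problem B.9.3 in the book of Greenlaw, Hoover, and Ruzzo \cite{GHR95}, and \cite{GHY26} record it as open.

\subparagraph{Coloring with More Colors}
Polylogarithmic depth is known with a larger palette. Derandomizing the splitting scheme of \cite{KS87}, the works \cite{BR91,MNN94} use $\Delta+O(\Delta^{1/2+c}\sqrt{\log n})$ colors for any constant $c>0$. Sharper discrepancy algorithms give $\Delta+O(\sqrt{\Delta\log n})$ colors \cite{MRS01}, even with near-linear work \cite{GG24}.

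\subparagraph{Other Related Work}
Sequentially, a $(\Delta+1)$-edge coloring can be found in randomized near-linear time \cite{ABB26}. Bipartite perfect matching was recently placed in \NC\ \cite{CGG26}. To our knowledge, matching in general graphs is not known to be in \NC, and we do not need it.

\subsection{Our Contribution}
We answer the question for all values of $\Delta$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm with $\poly(\log n)$ depth and $\poly(n)$ work that computes a $(\Delta+1)$-edge coloring of any simple $n$-vertex graph of maximum degree $\Delta$.
\end{theorem}

The exponents in both bounds are very large, and we have not tried to reduce them.

The idea we start from comes from the deterministic $2$-ruling set algorithm of Giliberti and Parsaeian \cite{GP24}. They replace one aggressive sampling step by a short sequence of mild ones. Each step takes roughly the square root of the number of surviving vertices in a neighborhood. It needs only an $O(\log n)$-bit seed, because moments of order $O(\log_\Delta n)$ suffice when there is polynomial slack. We apply this schedule to the vertices that may still change sides in a bipartition.

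\subsection{Edge Coloring: Technical Overview}
Assume that $G$ is $\Delta$-regular, and give each vertex a \textit{loop} that stands for its missing color. We must partition the resulting $(\Delta+1)$-regular graph into perfect matchings, where a loop covers its own vertex. By \cite{LPV81}, it is enough to partition it into regular subgraphs that are bipartite apart from their loops. The difficulty is that loops are scarce. On average, a color may miss only one vertex out of $\Delta+1$.

\subsubsection{Balanced Bipartitions}
\subparagraph{Random Bipartition}
Consider a component with $\Theta(\Delta)$ vertices. The sides of a random bipartition differ in size by about $\sqrt\Delta$, so any matching across it needs far too many loops. We first remove the imbalance fractionally, by letting each vertex change sides to an extent of about $\Delta^{-0.49}$. Rounding these amounts independently would leave an imbalance of about $\Delta^{1/4}$, which is still too much.

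\subparagraph{Gradual Rounding}
Instead, we round most of the fractional mass and hold back slightly more than its square root. The part held back cancels the rounding error of each neighborhood. After four such steps, little mass is left. We round the rest inside \textit{cells}, which are sets of at least $(1-o(1))\Delta$ vertices from which random walks behave alike. Each cell ends up with an imbalance of variance at most one. Spreading this imbalance along edges brings the use of loops strictly below budget, unless $G$ contains an almost isolated near-clique.

\subsubsection{From Bipartitions to Colors}
A few of these bipartitions let us color all but a polynomially small fraction of the edges, while a constant fraction of the loops stays unused. After $O(1)$ repetitions the degree is below $\Delta^{0.1}$. Loops are now plentiful relative to the degree, and $O(\log n)$ pseudorandom bipartitions absorb everything that remains. Near-cliques are set aside at the start and colored at the end with short augmenting paths.

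\subparagraph{Further Comparison}
The downsampling of \cite{GP24} tolerates a constant-factor error in each step, and it shortens seeds with a distance-$2$ coloring. We have to cancel the errors, and we shorten seeds with small-bias spaces because our estimates are not local. Decompositions into regular bipartite subgraphs were used by Ferber and Jain \cite{FJ20} to find $1$-factorizations of spectral expanders. Our treatment of near-cliques is a parallel version of the approach of Perkovi\'c and Reed \cite{PR97}. We also use the sampling analysis of \cite{SS11}, which we derandomize through trace moments as in \cite{DMVZ20}.

\section{Preliminaries}
Until the proof of Theorem~\ref{thm:main}, the graph $G$ is $\Delta$-regular, $n$ is large, and $\Delta\ge(\log n)^{10^5}$. We set $k=\Delta+1$ and $\gamma=10^{-4}$, and write $A\lesssim B$ for $A\le\Delta^{2\gamma}B$. We fix a sufficiently small constant $\eps>0$, and then a constant $\alpha>0$ that is sufficiently small in terms of $\eps$. Parameters such as $\Delta^{0.1}$ are rounded without comment.

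\subparagraph{Loops}
A \textit{loop} is incident to one vertex and adds \textit{one} to its degree. It does not make the vertex its own neighbor. An \textit{element} is an edge or a loop. Let $G^\circ$ be the $k$-regular graph obtained by adding a loop at every vertex of $G$. A \textit{perfect matching} is a $1$-regular set of elements. A \textit{fractional perfect matching} is a nonnegative weighting of the elements with total weight one at each vertex. A set of elements is \textit{bipartite} if its edges form a bipartite graph.

For $y\in\mathbb R^V$, let $y(e)=y_u+y_v$ for an edge $e=uv$, and $y(e)=y_v$ for the loop $e$ at $v$. For a set $F$ of elements, let $\norm y_F=\sum_{e\in F}|y(e)|$, and let $Q_F$ be the symmetric matrix with $y^\top Q_Fy=\sum_{e\in F}y(e)^2$. By diagonal dominance, each row of $(aQ_F+bI)^{-1}$ has $\ell_1$-norm at most $1/b$, for $a,b>0$. We write $A_u$ for row $u$ of a matrix $A$.

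\begin{lemma}\label{lem:norms}
Let $Z\subseteq F$ be sets of elements and $y\in\mathbb R^V$.
\begin{enumerate}
\item[(a)] If $Q_F\preceq aQ_Z+bI$ with $a,b\ge0$, then $\norm y_F\le2a\norm y_Z+b\norm y_1$.
\item[(b)] Suppose that every vertex has at most $d$ neighbors in $F$, where $d\ge2$, and that at least $\beta d$ of them have their loop in $Z$. Then $\beta d\norm y_1\le2\norm y_F+d\norm y_Z$. Moreover, $\beta I\preceq2Q_F$, and $\beta d\,y_v^2\le2y^\top Q_Fy$ for all $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds for $y\in\{0,\pm1\}^V$, because then $|y(e)|\le y(e)^2\le2|y(e)|$. The general case follows by integrating over the vectors with entries $\mathrm{sign}(y_v)\one[|y_v|>\lambda]$, for $\lambda>0$. For (b), use $|y_v|\le|y(uv)|+|y_u|$ and $y_v^2\le2y(uv)^2+2y_u^2$. Sum over the neighbors $u$ whose loop is in $Z$, and for the first two claims also over $v$.
\end{proof}

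\subparagraph{Primitives in NC}
Products, powers, and inverses of rational matrices are in \NC\ \cite{Csa76}. So are maximal independent sets (MIS) \cite{Lub86} and finding a perfect matching in a bipartite graph \cite{CGG26}. A bipartite graph of maximum degree $d$ can be $d$-edge-colored in \NC\ \cite{LPV81}. Hence a $d$-regular bipartite set of elements can be split into $d$ perfect matchings, with each loop taking the color missing at its vertex. We need two rounding tools.

\begin{lemma}[Lattice approximation \cite{GG24}]\label{lem:lattice}
Given $A\in[0,1]^{a\times b}$ and $p\in[0,1]^b$ with $a,b\le\poly(n)$, one can compute in \NC\ a vector $q\in\{0,1\}^b$ such that $|(Aq)_i-(Ap)_i|=O(\sqrt{(Ap)_i\log n}+\log n)$ for all $i$.
\end{lemma}

\begin{lemma}\label{lem:factor}
Let $Z$ be a bipartite set of elements, $\beta\in\mathbb Z^V$, and $0<\kappa\le c\le1-\kappa$. Suppose that $|\ip{\beta-c\deg_Z}{y}|\le\kappa\norm y_Z$ for all $y$. Then a subset of $Z$ with degree vector $\beta$ exists and can be found in \NC.
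\end{lemma}
\begin{proof}
The degree vectors of the weightings in $[-\kappa,\kappa]^Z$ form a compact convex set with support function $\kappa\norm y_Z$. This set therefore contains $\beta-c\deg_Z$, so some weighting in $[0,1]^Z$ has degree vector $\beta$. The incidence matrix of $Z$ is totally unimodular, so there is an integral one. Finding it means finding a subgraph of a bipartite graph with degrees in given intervals. This is a flow problem with polynomially bounded capacities, which reduces to bipartite perfect matching \cite{KUW86}.
\end{proof}

\subparagraph{Derandomization Framework}
The \textit{Fourier norm} of a function of bits is the sum of the absolute values of its Fourier coefficients. It is subadditive and submultiplicative, it bounds the function pointwise, and it equals one for the indicator of an affine subspace. For every constant $C$, one can construct in \NC\ an $n^{-C}$-biased sample space of size $\poly(n)$ on $\poly(n)$ bits \cite{NN93}. Using it in place of uniform bits changes the expectation of a function by at most $n^{-C}$ times its Fourier norm. We call a point of this space a \textit{seed}. The next lemma plays the role that $O(\log_\Delta n)$-wise independence plays in \cite{GP24}.

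\begin{lemma}\label{lem:seed}
Let $F$ be a square matrix of order $N\le\poly(n)$ that depends on the bits and always has real eigenvalues. Suppose that in each row the Fourier norms of the entries sum to $\Delta^{O(1)}$. Suppose also that, for uniform bits, the spectral radius of $F$ is at most $\theta$ with probability $1-n^{-\omega(1)}$, where $\theta\ge\Delta^{-O(1)}$. If $C$ is large enough, then for a random seed it is at most $\Delta^\gamma\theta$ with probability at least $1-n^{-20}$.
\end{lemma}
\begin{proof}
Take an even $q=O(\log_\Delta n)$ with $\Delta^{\gamma q}\ge3Nn^{20}$. The Fourier norm of $\operatorname{tr}F^q$ is at most $N\Delta^{O(q)}=n^{O(1)}$, and $\theta^q\ge n^{-O(1)}$. So $\E\operatorname{tr}F^q\le2N\theta^q$ for uniform bits, and $\E\operatorname{tr}F^q\le3N\theta^q$ for a random seed. Apply Markov's inequality.
\end{proof}

We describe every random step with independent choices and run it with a fresh seed. Apart from the labels in Section~\ref{sec:finish}, each choice has $\Delta^{O(1)}$ outcomes. We implement it with $O(\log\Delta)$ bits, up to an error of $\Delta^{-100}$ in total variation. A bounded function of $O(1)$ choices then has Fourier norm $\Delta^{O(1)}$. The quantities we estimate are linear combinations of such functions, with coefficients of total size $\Delta^{O(1)}$. The rounding and the bias change their first two moments negligibly, and we ignore this change.

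We apply Lemma~\ref{lem:seed} to the tail bounds of Hoeffding, Bernstein, and McDiarmid, and to the following two facts. For uniform bits, each holds with probability $1-n^{-\omega(1)}$.
\begin{itemize}
\item A quadratic polynomial in random signs is within $\log^2n$ standard deviations of its mean \cite[Chapter~9]{OD14}.
\item Consider a sum of independent positive semidefinite matrices of order $n$ and norm at most $\theta\le1$. If its mean is $\preceq I$, then it is within $\sqrt\theta\log^2n$ of its mean in spectral norm \cite{Tro12}.
\end{itemize}
For a matrix $B^{-1/2}FB^{-1/2}$, we apply Lemma~\ref{lem:seed} to the similar matrix $B^{-1}F$. The sign $\lesssim$ absorbs both the logarithms and the factor $\Delta^\gamma$.

\section{Fractional Matchings with Bipartite Support}\label{sec:frac}
We begin with the vertex sets that have no loops to spare, and with the partial colorings that our algorithm passes through. Let $\partial S$ be the set of edges of $G$ that leave $S$.

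\begin{definition}[Tight Set]
A set $S\subseteq V$ is tight if $|S|\ge2$ and $|S|+|\partial S|\le(1+\eps)k$.
\end{definition}

In Sections~\ref{sec:frac}--\ref{sec:finish} we assume that $G$ has no tight set. Section~\ref{sec:dense} removes this assumption.

\begin{definition}[Residual Instance]
A residual instance $(H,d,W)$ consists of a $d$-regular subgraph $H$ of $G^\circ$, a partition of the other elements into $k-d$ perfect matchings, and a set $W$ of vertices whose loops are in $H$. For some constant $\delta>0$, every vertex has $(\delta+o(1))d$ neighbors in $W$ in the graph $H$, and $(\delta+o(1))\Delta$ in the graph $G$. The instance $(G^\circ,k,V)$ is called initial. In any other instance, two distinct vertices have $o(d)$ common neighbors in $H$.
\end{definition}

Fix a residual instance with $d\ge\Delta^{0.1}$, so that $\Delta^{2\gamma}\le d^{0.002}$. Neighborhoods $N(u)$ refer to $H$. The goal of this section is the following lemma.

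\begin{lemma}\label{lem:list}
One can compute in \NC\ a list of fractional perfect matchings of $H$ with these properties.
\begin{enumerate}
\item[(a)] Each member has a bipartite support, in which every vertex has at least $\delta d/3$ neighbors in $W$. Its positive edge weights lie in $[1/(2d),4/d]$. Loops at $W$ have weight between $\Omega(1/d)$ and $d^{-0.63}$, and the other loops of $H$ have weight $1/d$.
\item[(b)] On average over the list, each edge has weight at most $(1+d^{-0.4})/d$, and each loop at $W$ has weight at most $(1-\alpha/3)/d$.
\end{enumerate}
\end{lemma}

Let $P$ be the adjacency matrix of the edges of $H$, divided by $d$. Its row sum $p_u$ is $1-1/d$ if $u$ has a loop in $H$, and $1$ otherwise. With $T=d^{0.3}$, let
\[
\Gamma=\frac1T\sum_{t=1}^TP^t,\qquad \Theta=\frac1T\sum_{t=0}^{T-1}\sum_{i=0}^{t-1}P^i,\qquad\text{so that}\qquad P=(I-P)P\Theta+\Gamma .
\]
The entries of $\Gamma$ lie in $[0,1/d]$, and its row sums are at most one. The matrix $P\Gamma-\Gamma=(P^{T+1}-P)/T$ has entries of size at most $1/(Td)$ and rows of $\ell_1$-norm at most $2/T$. We first group together vertices whose rows of $\Gamma$ are close.

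\begin{lemma}\label{lem:cells}
One can compute in \NC\ disjoint vertex sets, called cells, of size between $(1-o(1))d$ and $2d$, with the following property. Let $K$ be the orthogonal projection that averages a vector over each cell and is zero outside the cells. Then $\norm{(I-K)\Gamma_w}_2^2=O(d^{-1.09})$ for all $w$.
\end{lemma}
\begin{proof}
Let $\mathrm{dist}(u,v)=\sqrt d\,\norm{\Gamma_u-\Gamma_v}_2$, let $\mu_u=\sum_vP_{uv}\,\mathrm{dist}(u,v)^2$, and let $\nu_u=d\norm{\Gamma_u}_2^2\le1$. Expanding the squares gives
\[
\mu_u\le(P\nu-\nu)_u+2d\ip{\Gamma_u}{\Gamma_u-(P\Gamma)_u}\le(P\nu-\nu)_u+4/T .
\]
Hence $(\Gamma\mu)_w\le6/T$ for all $w$. Call $u$ \textit{good} if $\mu_u\le d^{-0.21}$. Each row $\Gamma_w$ has mass at most $6d^{-0.09}$ on the vertices that are not good. A good vertex has $(1-o(1))d$ neighbors within distance $\tau=d^{-0.1}$.

Using an MIS, choose a maximal set of good vertices at pairwise distance more than $2\tau$. Assign each vertex within distance $2\tau$ of this set to its nearest member. All good vertices are assigned. Each class has diameter at most $4\tau$ and contains the $\tau$-ball around its center, so it can be cut into cells of the required size.

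For $v,v'$ in one cell, Cauchy--Schwarz gives
\[
|\Gamma_{wv}-\Gamma_{wv'}|\le|\ip{P_w}{\Gamma_v-\Gamma_{v'}}|+\frac2{Td}\le\frac{5\tau}d .
\]
Therefore $\norm{(I-K)\Gamma_w}_2^2=\ip{\Gamma_w}{(I-K)\Gamma_w}\le5\tau/d+6d^{-0.09}/d$.
\end{proof}

\subsection{The Algorithm}
We describe a random fractional perfect matching that depends on seven seeds. The list is obtained by trying all of them.

\subparagraph{Signing Step}
Choose $s\in\{\pm1\}^V$ uniformly and let $D=\mathrm{diag}(s)$. An edge $uv$ is \textit{crossing} if $s_u\ne s_v$. With $\rho=d^{-0.49}$, define
\[
\chi=(1-2\rho)\big((1+\tfrac1d)I+P\big)^{-1}DPs,\qquad m_u=\rho+\chi_u,
\]
and give each edge $uv$ the weight
\[
x^0_{uv}=\big((1-2\rho)(1-s_us_v)+m_u+m_v\big)/d .
\]
On a non-crossing edge, the share $m_u/d$ stands for the case that $u$ changes sides. The total of these shares at $u$ is $b_u=m_u\,|\{v\in N(u):s_v=s_u\}|/d$.

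\subparagraph{Downsampling Step}
Let $\rho_1=\rho$ and $d\rho_{j+1}=d^{0.015}\sqrt{d\rho_j}$. Thus $d\rho_1,\dots,d\rho_5$ are $d^{0.51}$, $d^{0.27}$, $d^{0.15}$, $d^{0.09}$, $d^{0.06}$. Start with $b^{(1)}=b$. For $j=1,\dots,4$, choose $z^{(j)}\in\{0,1\}^V$ with independent coordinates and mean $b^{(j)}-\rho_{j+1}\one$, and set
\[
\psi_j=D\big(z^{(j)}-b^{(j)}+\rho_{j+1}\one\big),\qquad b^{(j+1)}=\rho_{j+1}\one-DP\psi_j .
\]

\subparagraph{Cell Step}
Split each cell $C$ into two \textit{parts} according to $s$. For a part of total $b^{(5)}$-mass $M$, draw $\lceil M\rceil$ independent \textit{candidates}, each equal to $v$ with probability $b^{(5)}_v/M$. A vertex $v$ outside the cells becomes a candidate independently with probability $b^{(5)}_v$.

Then, with a separate seed, choose a uniform \textit{threshold} $\theta_C\in[0,1)$ for each cell. Each part of $C$ selects its first $\lfloor M+\theta_C\rfloor$ candidates. Candidates outside the cells are always selected. Let $z^{(5)}_v$ be the number of times $v$ is selected, and let $f=D(z^{(5)}-b^{(5)})$.

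\subparagraph{Flipping Step}
Let $z'=z^{(1)}+\dots+z^{(5)}$ and $z_v=\min(z'_v,1)$. The vertices with $z_v=1$ change sides. Give each edge the weight
\[
x_{uv}=\begin{cases}
x^0_{uv}\,\dfrac{1-z_u}{1-b_u}\,\dfrac{1-z_v}{1-b_v}&\text{if }s_u\ne s_v,\\[3mm]
\dfrac{m_u}d\,\dfrac{z_u}{b_u}\,\dfrac{1-z_v}{1-b_v}+\dfrac{m_v}d\,\dfrac{z_v}{b_v}\,\dfrac{1-z_u}{1-b_u}&\text{if }s_u=s_v.
\end{cases}
\]
Call an edge \textit{active} if its weight is positive. Active edges join opposite sides of the new bipartition. No other edge will receive weight.

\subparagraph{Routing Step}
Let $U$ consist of all candidates and all $v$ with $z^{(j)}_v=1$ for some $j\le4$. This set contains every flipped vertex and does not depend on the thresholds. Let $X$ be the graph on $V$ formed by the crossing edges with no endpoint in $U$, and let $L$ be its Laplacian. The matrix $R=(I+L/4)^{-1}$ is nonnegative and doubly stochastic. Define
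\[
q=\psi_1+\dots+\psi_4+\Theta f,\qquad \omega=-2DPq+\frac{\one_W-(\delta/2)\one}d,\qquad \varphi=2R\Gamma Kf .
\]
Add $\frac2d(\omega_u+\omega_v)-\frac14(s_u\varphi_u+s_v\varphi_v)$ to each edge $uv$ of $X$. Give weight $1/d$ to the loops of $H$ outside $W$. Let $g_u$ be the resulting total weight at $u$, minus one.

\subparagraph{Repair Step}
Perform the following operations in order, each at all vertices simultaneously.
\begin{enumerate}
\item If the instance is not initial, each vertex of total weight below one adds its deficit evenly to its active edges.
\item Each vertex of total weight above one subtracts its excess evenly from its active edges to $W$.
\item Each active edge with both ends in $W$ loses $\alpha/(10d^2)$.
\item Only vertices of $W$ now have a deficit. Each of them puts its deficit on its loop.
\end{enumerate}

\subsection{Analysis}
We first collect the concentration bounds that the algorithm relies on. Candidates are counted with multiplicity.

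\begin{lemma}\label{lem:conc}
The following hold with probability $1-O(n^{-10})$.
\begin{enumerate}
\item[(a)] $\norm\chi_\infty\lesssim d^{-1/2}$. Also, $|\sum_{v\in A}s_v|\lesssim\sqrt{|A|}$ whenever $A$ is a cell, a set $N(u)\cap W$, or a set $N(u)\cap N(w)$, where $u=w$ is allowed.
\item[(b)] For $j\le4$, we have $\norm{P\psi_j}_\infty\lesssim\sqrt{\rho_j/d}$, and each neighborhood contains $O(d\rho_j)$ ones of $z^{(j)}$. Each neighborhood contains $O(d\rho_5)$ candidates.
\item[(c)] $|\ip a{z-b}|=O(d\rho_2)$ for each of $2n$ given vectors $a$ that are determined by $s$, have entries $O(1)$, and are each supported on a neighborhood.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B=(1+1/d)I+P$ and let $y$ be row $w$ of $B^{-1}=\sum_{t\ge0}(1+1/d)^{-t-1}(-P)^t$. The series gives $\norm y_1\le d$. It also gives $y_w\le2$, because the entries of $P^t$ are at most $1/d$ for $t\ge1$. Now
\[
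\chi_w=\frac{1-2\rho}d\sum_{uv\in H}y(uv)\,s_us_v
\]
is a quadratic polynomial with mean zero and Fourier norm at most $d$. Its variance is at most $y^\top By/d=y_w/d\le2/d$. This bounds $\chi$, and the rest of (a) is Hoeffding's inequality.

By (a), $b_u=(1/2+o(1))\rho$. Part (b) follows from Bernstein's inequality, one step at a time. Indeed, the bound on $P\psi_j$ is $o(\rho_{j+1})$, so $b^{(j+1)}_u=(1+o(1))\rho_{j+1}$ and the next step is well defined. Each part of a cell has at least $d/3$ vertices by (a), so its mass is at least one. A vertex is therefore drawn as a candidate $O(\rho_5)$ times in expectation.

For (c), write $z-b=D\psi_1-\rho_2\one+(z-z^{(1)})$. Bernstein's inequality gives $|\ip a{D\psi_1}|\lesssim\sqrt{d\rho_1}$. The other two terms contribute $O(d\rho_2)$ by (b), whatever the thresholds are.
\end{proof}

We discard the seeds that violate one of the bounds in this proof. This does not restrict the thresholds, and it has a negligible effect on the expectations below. Note that each vertex lies in $U$ with probability $O(\rho)$ and has $O(\rho d)$ neighbors in $U$. Consequently, each vertex has $(1/2+o(1))d$ active edges, of which $(\delta/2+o(1))d$ lead to $W$. Each vertex outside $U$ has degree $(1/2+O(\rho))d$ in $X$.

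Next we examine the Cell Step. The two parts of a cell share a threshold, so their rounding errors largely cancel.

\begin{lemma}\label{lem:var}
Given everything before the Cell Step, $\E\ip yf^2=O(\rho_5)\norm y_2^2$ for every fixed $y$. Given everything but the thresholds, $\varphi_w$ has mean zero and
\[
\E\varphi_w^2\le\frac{1+o(1)}d\max_v(R\Gamma)_{wv}.
\]
Moreover, $\norm\varphi_\infty\le(2+o(1))/d$ always holds.
\end{lemma}
\begin{proof}
The number of candidates selected in a part has mean $M$ and variance at most $1\le M$. So $f$ has mean zero. By the law of total variance, the contribution of a part to $\ip yf$ has variance at most $\sum_vb_v^{(5)}y_v^2$, where $v$ ranges over the part. The same bound holds for a vertex outside the cells. Only the two parts of one cell depend on each other, which costs a factor of two.

Let $F_C=\sum_{v\in C}f_v$, and let $M_+$ and $M_-$ be the masses of the parts of $C$. Then
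\[
F_C=\lfloor M_++\theta_C\rfloor-\lfloor M_-+\theta_C\rfloor-(M_+-M_-).
\]
This variable has mean zero and takes at most two values, which differ by one. Hence $|2F_C|\le2$ and $\E(2F_C)^2\le1$. The vector $2Kf$ equals $2F_C/|C|$ on $C$, which gives the bound on $\norm\varphi_\infty$. For $\nu=(R\Gamma)_w$, independence gives
\[
\E\varphi_w^2\le\sum_C\Big(\frac1{|C|}\sum_{v\in C}\nu_v\Big)^2\le\frac{1+o(1)}d\norm\nu_2^2 .
\]
Finally, $\norm\nu_2^2\le\norm\nu_\infty$ because $\norm\nu_1\le1$.
\end{proof}

We now show that, after routing, $\varphi$ is the only error that matters.

\begin{lemma}\label{lem:defect}
After the Routing Step, every active edge has weight $(2+O(\rho))/d$, apart from the term $-\frac14(s_u\varphi_u+s_v\varphi_v)$ on the edges of $X$. Moreover, $g=D\varphi+\eta$, where $\norm\eta_\infty=O(d^{-0.64})$ and $\E|\eta_u|=o(1/d)$ for all $u$.
\end{lemma}
\begin{proof}
We have $m_u/b_u=2+O(\rho)$, so the Flipping Step gives each active edge the weight $(2+O(\rho))/d$. Lemma~\ref{lem:conc}(b) gives $\norm{Pf}_\infty=O(\rho_5)$. Hence $\norm{Pq}_\infty$ and $\norm\omega_\infty$ are $O(\rho_2+T\rho_5)=O(d^{-0.64})$. This proves the first claim.

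By the definition of $\chi$, the total $x^0$-weight at $u$ is
\[
p_u-(1-2\rho)s_u(Ps)_u+p_u\chi_u+(P\chi)_u=p_u+O(\rho/d).
\]
Fix the value of $z_u$, and view the total weight at $u$ after the Flipping Step as an affine function of $(z_v)_{v\in N(u)}$. For $z_u=1$, this function equals $1$ at $b$ and has coefficients $O(1/d)$. For $z_u=0$, it equals $p_u+O(\rho/d)$ at $b$ and has coefficients $2s_us_v/d+O(\rho/d)$. Apply Lemma~\ref{lem:conc}(c), after scaling, to the coefficients in the first case and to their $O(\rho/d)$ terms in the second. A flipped vertex then has total weight $1+O(\rho_2)$. Any other vertex has total weight
\begin{equation}\label{eq:flip}
p_u+2s_u\big(PD(z-b)\big)_u+O(\rho\rho_2),
\end{equation}
which is also $1+O(\rho_2)$ by Lemma~\ref{lem:conc}(b). So $\eta_u=O(\rho_2)$ if $u\in U$, and this case adds $O(\rho\rho_2)=O(d^{-1.22})$ to $\E|\eta_u|$.

Now let $u\notin U$. We have $\E(z'_v-z_v)=O(\rho\rho_2)$, since this difference is at most the number of pairs of occasions on which $v$ is chosen. Replacing $z$ by $z'$ in \eqref{eq:flip} therefore causes an error that is always $O(\rho_2)$ and is $O(\rho\rho_2)$ in expectation. The Downsampling Step satisfies $D(z^{(j)}+b^{(j+1)}-b^{(j)})=(I-P)\psi_j$. Summing over $j$ and multiplying by $P$ gives
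\begin{equation}\label{eq:tele}
PD(z'-b)=(I-P)P(\psi_1+\dots+\psi_4)+Pf=(I-P)Pq+\Gamma f .
\end{equation}

The matrix $P-DPD$ has entries $2/d$ on crossing edges and zero elsewhere. So the $\omega$-terms add $((I+P-DPD)\omega)_u$ to the weight at $u$, up to an error of $O(\rho\norm\omega_\infty)=o(1/d)$. Each vertex has $(\delta/2+o(1))d$ crossing edges to $W$, so entrywise
\begin{equation}\label{eq:route}
(I+P-DPD)\omega=-2D(I-P)Pq-2PDPq+\one_W/d+o(1/d).
\end{equation}
The $\varphi$-terms add $-\frac14s_u(L\varphi)_u=s_u(\varphi-2\Gamma Kf)_u$. The terms $p_u$ and $\one_W(u)/d$, together with the loop weight at $u$, sum to one. Combining \eqref{eq:flip}--\eqref{eq:route}, we find that, up to the errors already bounded,
\[
\eta_u=2s_u\big(\Gamma(I-K)f\big)_u-2(PDPq)_u .
\]
Both terms are always $O(d^{-0.64})$. By Lemmas~\ref{lem:cells} and~\ref{lem:var}, the first has second moment $O(\rho_5d^{-1.09})=O(d^{-2.03})$. For the second, let $y=(PDP)_u$. Lemma~\ref{lem:conc}(a) gives
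\[
\norm y_2^2=d^{-4}\sum_w\Big(\sum_{v\in N(u)\cap N(w)}s_v\Big)^2\le\Delta^{4\gamma}d^{-2}\le d^{-1.996}.
\]
The vector $y$ depends only on $s$, and $\norm{\Theta y}_2\le T\norm y_2$. Hence $\E\ip yq^2=O(\rho+T^2\rho_5)\norm y_2^2=o(d^{-2})$.
\end{proof}

Since the entries of $\Gamma$ are at most $1/d$, we already have $\E|\varphi_w|\le(1+o(1))/d$. This would use up all the loops. The next lemma saves a constant fraction of them, and it is the only place where we need the absence of tight sets.

\begin{lemma}\label{lem:save}
In the initial instance, each vertex $w$ satisfies $\max_v(R\Gamma)_{wv}\le(1-\alpha)/d$ with probability $1-o(1)$. In any other instance, all entries of $R\Gamma$ are $o(1/d)$.
\end{lemma}
\begin{proof}
In a non-initial instance, the off-diagonal entries of $P^2$ are $o(1/d)$. So are all entries of $P^t$ for $t\ge3$, and hence those of $\Gamma$ and $R\Gamma$.

In the initial instance, $d=k$. Let $S_w=\{v:|N(v)\cap N(w)|>d/2\}$. If $|\partial S_w|\ge\eps d/2$, fix $\lceil\eps d/2\rceil$ edges of $\partial S_w$ in advance. With probability $1-o(1)$, we have $w\notin U$ and at least a third of the fixed edges lie in $X$. This follows from Chebyshev's inequality for the number of crossing edges and Markov's inequality for the number that meet $U$. Assume this event.

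Since $R\Gamma=RP\cdot\frac1T\sum_{t<T}P^t$, it suffices to bound row $w$ of $RP$. Suppose that $h=R\one_{N(u)}$ has $h_w>1-\alpha$ for some $u$. We know that
\[
h\in[0,1]^V,\qquad\sum_vh_v=d-1,\qquad h+Lh/4=\one_{N(u)} .
\]
At a vertex outside $U$, the value of $h$ is thus within $O(1/d)$ of its average over the $X$-neighbors. Choose an $X$-neighbor $w'$ of $w$ with $h_{w'}\ge1-\alpha-o(1)$. As $X$ is bipartite, the $X$-neighborhoods of $w$ and $w'$ are disjoint. Their union $A$ has size $(1+o(1))d$ and carries $h$-mass at least $(1-\alpha-o(1))d$. Hence
\[
\sum_vh_v(1-h_v)\le\norm{h-\one_A}_1\le3\alpha d,\qquad 0\le h^\top Lh=4\ip h{\one_{N(u)}-h}\le12\alpha d .
\]
In particular, $\ip h{\one_{N(u)}}\ge\ip hh\ge(1-O(\alpha))d$. So $A$ and $N(u)$ differ in $O(\alpha d)$ vertices.

No vertex $v\notin U$ has $h_v\in[0.1,0.9]$. Otherwise, each of its $X$-neighbors $v'$ would contribute at least $1/400$ to $(h_v-h_{v'})^2+h_{v'}(1-h_{v'})$, contradicting the bounds above. Let $S=\{v\notin U:h_v>0.9\}$. Then $S$ differs from $A$, and hence from $N(u)$, in $O(\alpha d)$ vertices. Each edge of $X$ that leaves $S$ contributes at least $0.64$ to $h^\top Lh$, so there are $O(\alpha d)$ such edges.

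By Lemma~\ref{lem:conc}(a), a vertex $v\notin U$ has $\frac12|N(v)\cap N(u)|+o(d)$ $X$-neighbors in $N(u)$. So $|N(v)\cap N(u)|$ is $(1-O(\alpha))d$ if $v\in S$, and $O(\alpha d)$ otherwise. Since $w\in S$, the same holds with $N(w)$ in place of $N(u)$. This means that $S=S_w\setminus U$. Counting the edges between $N(w)$ and $U$ gives $|S_w\cap U|=o(d)$, so $|S_w|=(1\pm O(\alpha))d$. Because $S_w$ is not tight, $|\partial S_w|\ge\eps d/2$. Then at least $\eps d/6$ edges of $X$ leave $S$, which is impossible when $\alpha$ is small in terms of $\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
There are $\poly(n)$ tuples of seeds, and each is checked and processed in \NC. Since $\norm g_\infty=O(d^{-0.64})$, the Repair Step changes edge weights by $O(d^{-1.64})$ and creates loop weights of $O(d^{-0.64})$. Its third operation adds between $\alpha\delta/(30d)$ and $\alpha/(10d)$ to each loop at $W$. The $\varphi$-term on an edge is at most $(1+o(1))/d$ in absolute value. This proves (a).

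An edge is crossing with probability $1/2$ and meets $U$ with probability $O(\rho)$. Its $\varphi$-term has mean zero. So its expected weight is $(1+O(\rho))/d$.

It remains to bound the deficit at $v\in W$ after the first two operations. In a non-initial instance, $\E|g_u|=o(1/d)$ for all $u$, by Lemmas~\ref{lem:var}--\ref{lem:save}. Each operation passes an $O(1/d)$ fraction of a vertex's error to each neighbor, so the expected deficit is $o(1/d)$.

In the initial instance, the deficit is at most
\[
g_v^-+\frac{2+o(1)}d\sum_{u:\,uv\text{ active}}g_u^+,
\]
where $g^+$ and $g^-$ are the positive and negative parts of $g$. At an expected cost of $o(1/d)$, we may replace $g$ by $D\varphi$ and keep only the edges of $X$ in the sum. Now condition on everything but the thresholds, which fixes $X$. Since $\varphi_u$ has mean zero, both parts of $s_u\varphi_u$ have expectation $\frac12\E|\varphi_u|$. By Lemmas~\ref{lem:var} and~\ref{lem:save}, this is at most $(1-\alpha/2+o(1))/(2d)$, except on an event of probability $o(1)$ on which it is $O(1/d)$. The degrees in $X$ are at most $(1/2+o(1))d$, so the expected deficit is at most $(1-\alpha/2+o(1))/d$. Adding $\alpha/(10d)$ proves (b).
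\end{proof}

\section{Deterministic Degree Reduction}\label{sec:reduce}
We now turn the fractional matchings into color classes. We choose a few members of the list and divide the elements among them. Each member receives slightly more than it needs, which leaves room to make all its degrees exact.

\begin{lemma}\label{lem:reduce}
Given a residual instance $(H,d,W)$ with $d\ge\Delta^{0.1}$ and constant $\delta$, one can compute in \NC\ a residual instance $(H',d',W')$ with $d'=(1+o(1))d^{0.98}$ and constant $\alpha\delta/4$.
\end{lemma}
\begin{proof}
Take the list of Lemma~\ref{lem:list}, repeating it if it has fewer than $d$ members. Apply Lemma~\ref{lem:lattice} to the uniform vector of total mass $d^{0.4}$. We use one row for the number of chosen members, one for each edge (its weights multiplied by $d/4$), and one for each loop at $W$ (its weights multiplied by $d^{0.63}$). This selects $t=(1+o(1))d^{0.4}$ members $x^1,\dots,x^t$. Their average is at most $(1+d^{-0.1})/d$ on every element, and at most $(1-\alpha/3+o(1))/d$ on every loop at $W$.

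Let $\xi=d^{-0.02}$, $a=\lfloor(1-\xi)d/t\rfloor$, and $\pi_{je}=(1+\xi^2)a\,x^j_e$. Independently for each element $e$, choose at most one of the following outcomes. It joins the set $Z_j$ with probability $\pi_{je}$. An edge is \textit{kept} with probability $\xi-2\xi^2$, and a loop at $W$ is kept with probability $\alpha/4$. By the bounds on the averages, these probabilities sum to at most one.

We claim that, for almost every seed, each $Z_j$ contains an $a$-regular subgraph. Fix $j$ and drop it from the notation. Let $F$ be the support of $x$, so that $\pi_e=\Omega(1/t)$ on $F$, and let $B=Q_F+I$. Lemma~\ref{lem:norms}(b), with both sets equal to $F$, gives
\[
\norm y_1=O(\norm y_F),\qquad B\preceq O(1)\,Q_F,\qquad y_v^2=O(1/d)\,y^\top By .
\]
By the last bound, $Q_{\{e\}}/\pi_e\preceq O(t/d)B$ for $e\in F$. The matrix $\sum_{e\in Z}Q_{\{e\}}/\pi_e$ has mean $Q_F$, so matrix concentration shows that it is $\succeq Q_F-o(1)B\succeq Q_F/2$. Lemma~\ref{lem:norms}(a) then gives $\norm y_F=O(t)\norm y_Z$.

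Let $c=1/(1+\xi^2)$ and $\zeta=B^{-1}(a\one-c\deg_Z)$. With $y^w=(B^{-1})_w$, we have
\[
\zeta_w=\sum_{e\in F}\big(ax_e-c\one[e\in Z]\big)\,y^w(e).
\]
The terms are independent and have mean zero, and $\sum_ey^w(e)^2\le(B^{-1})_{ww}=O(1/d)$. Hoeffding's inequality gives $\norm\zeta_\infty\lesssim d^{-1/2}$. Hence, for all $y$,
\[
|\ip{a\one-c\deg_Z}y|=|\zeta^\top By|\le\norm\zeta_\infty\big(2\norm y_F+\norm y_1\big)\le d^{-0.09}\norm y_Z .
\]
Lemma~\ref{lem:factor} with $\kappa=\xi^2/2$ now yields the $a$-regular subgraph.

Split these $t$ bipartite subgraphs into perfect matchings. Let $H'$ be the rest of $H$, and let $W'$ be the set of vertices with a kept loop. Then $H'$ is regular of degree $d'=d-ta=(1+o(1))\xi d$. By Hoeffding's inequality, the following also hold for almost every seed.
\begin{itemize}
\item Each vertex has $(1+o(1))\xi d$ kept edges, of which $(\alpha\delta/4+o(1))\xi d$ lead to $W'$.
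\item Two distinct vertices have $O(\xi^2d)$ common neighbors along kept edges.
\item Each vertex has $(\alpha\delta/4+o(1))\Delta$ neighbors in $W'$ in the graph $G$.
\end{itemize}
All kept edges are in $H'$, so only $o(d')$ edges of $H'$ at any vertex are not kept. Thus $(H',d',W')$ is a residual instance. We try all seeds in parallel and use one that succeeds.
\end{proof}

\section{Coloring the Low-Degree Remainder}\label{sec:finish}
The previous section always leaves some edges over. To finish, we use a sequence of bipartitions such that every edge crosses at least one. An edge that crosses two consecutive bipartitions may go to either, and this freedom makes all the pieces regular. The graph $H$ alone may have too few such edges, so we first uncolor a few perfect matchings.

\begin{lemma}\label{lem:finish}
Given a residual instance $(H,d,W)$ with $d<\Delta^{0.1}$, one can partition $G^\circ$ into $k$ perfect matchings in \NC.
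\end{lemma}
\begin{proof}
Let $\mathcal M$ be the family of $k-d$ perfect matchings outside $H$. Let $\ell$ be the least power of two with $\ell\ge20\log_2n$.

\medskip\noindent\textit{Labels.}
Give each vertex a uniform label in $\{0,1\}^\ell$. The \textit{pattern} of an edge is the XOR of the labels of its ends. The pattern of a loop is a fresh uniform string. Each element $e$ also picks a uniform starting position in $[\ell]$. Its \textit{index} $\iota(e)$ is the first position, in cyclic order from there, at which its pattern is one (and $\ell$ if there is none). For $1\le i<\ell$, let $G_i$ consist of the elements of $G^\circ$ of index $i$ whose pattern is also one at position $i+1$. Let $N_i(v)$ be the neighborhood of $v$ in $G_i$, and let
\[
h_i(e)=\one[\iota(e)\le i]-\tfrac12\one[e\in G_i]-\frac{4i-1}{4\ell},\qquad h_i(J,u)=\sum_{e\in J:\,u\in e}h_i(e).
\]
Given the label of one end of $e$, each index has probability $1/\ell$ and $\Pr[e\in G_i]=1/(2\ell)$, up to $O(2^{-\ell})$. So $h_i(e)$ has conditional mean $O(2^{-\ell})$. We pick a seed for which no pattern is zero and, for all $i$ and $v$:
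\begin{enumerate}
\item[(i)] $|N_i(v)|=\Delta/(2\ell)\pm\Delta^{0.51}$ and $|h_i(G^\circ,v)|\le\Delta^{0.51}$;
\item[(ii)] at least $\delta\Delta/(5\ell^2)$ vertices of $N_i(v)\cap W$ have their loop in $G_i$;
\item[(iii)] $|\sum_{u\in N_i(v)}h_i(J,u)|$ is at most $\Delta^{0.51}$ for $J\in\mathcal M$, and at most $\Delta^{0.66}$ for $J=H$.
\end{enumerate}
To see that such a seed exists, first use uniform bits and fix the label of $v$. Then (i) and (ii) concern sums of independent variables. In (iii), let $d_J$ be the degree of $J$. At most $d_J$ of the terms $\one[uv\in G_i]h_i(e)$ have $e=uv$, and all others have mean $O(2^{-\ell})$. The sum depends on $O(\Delta d_J)$ independent choices, each of which affects it by $O(d_J)$. So McDiarmid's inequality applies at scale $d_J^{3/2}\sqrt\Delta$. Each indicator in $h_i$ is a sum of at most $\ell^2$ indicators of affine subspaces, so Lemma~\ref{lem:seed} transfers these bounds to a random seed. A zero pattern is also an affine event, and it has probability at most $2^{-\ell}+n^{-C}$.

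\medskip\noindent\textit{Uncoloring.}
Choose each member of $\mathcal M$ independently with probability $p=\Delta^{-0.8}$. Let $F$ be the union of $H$, the chosen matchings, and fewer than $4\ell$ further members of $\mathcal M$, so that the degree $r$ of $F$ is divisible by $4\ell$. Put $Z_i=F\cap G_i$ and $g_i(u)=h_i(F,u)$. For almost every seed,
\begin{equation}\label{eq:sample}
r\le2\Delta^{0.2},\qquad\norm{g_i}_\infty\le\Delta^{0.11},\qquad pQ_{G_i}\preceq2Q_{Z_i}+\Delta^{0.01}I .
\end{equation}
The first two bounds follow from Bernstein's inequality and (i). For the third, apply matrix concentration relative to $pQ_{G_i}+\Delta^{0.01}I$. Each matching $M$ has $Q_{M\cap G_i}\preceq2I$, and the sum over the chosen matchings has mean $pQ_{G_i\setminus H}\succeq pQ_{G_i}-I$.

\medskip\noindent\textit{Exact degrees.}
The loops at $W$ are in $F$. So Lemma~\ref{lem:norms}, with \eqref{eq:sample} and (ii), gives
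\[
\frac{\norm y_{G_i}}\Delta\le4\Delta^{-0.2}\norm y_{Z_i}+\Delta^{-0.19}\norm y_1,\qquad\frac\delta{5\ell^2}\norm y_1\le\frac{2\norm y_{G_i}}\Delta+\norm y_{Z_i}.
\]
Together they imply $\norm y_1=O(\ell^2)\norm y_{Z_i}$ and $\norm y_{G_i}=O(\ell^2\Delta^{0.81})\norm y_{Z_i}$. Next, consider the identity
\[
\sum_u|N_i(u)|\,g_i(u)y_u=\sum_u\sum_{v\in N_i(u)}g_i(u)\,y(uv)-\sum_vy_v\sum_{u\in N_i(v)}g_i(u).
\]
With (i), (iii), and \eqref{eq:sample}, it yields
\[
\frac\Delta{2\ell}\,|\ip{g_i}y|\le2\Delta^{0.11}\norm y_{G_i}+\Delta^{0.72}\norm y_1,
\]
and hence $|\ip{g_i}y|\le\frac12\norm y_{Z_i}$. Let $F_i$ be the set of elements of $F$ of index at most $i$. By the definition of $h_i$, the integer vector $\beta_i=\deg_{F_i}-\frac{(4i-1)r}{4\ell}\one$ equals $\frac12\deg_{Z_i}+g_i$. Lemma~\ref{lem:factor}, with $c=\kappa=1/2$, finds $Y_i\subseteq Z_i$ with degree vector $\beta_i$. We try all seeds and use one for which every $Y_i$ is found.

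The sets $F_i\setminus Y_i$ are regular and nested. Together with $\emptyset$ and $F$, their consecutive differences partition $F$ into $\ell$ regular pieces. An edge of the $i$-th piece has index $i$ or lies in $Y_{i-1}$. In both cases, the labels of its ends differ at position $i$. So every piece is bipartite and splits into perfect matchings.
\end{proof}

\section{Coloring Tight Sets}\label{sec:dense}
It remains to handle graphs that have tight sets. We first show that the edges inside such sets can be postponed.

\begin{lemma}\label{lem:lift}
Every tight set $S$ has $k\le|S|\le(1+\eps)k$ and $|\partial S|\le\eps k$. The tight sets are pairwise disjoint and can be found in \NC. One can also build in \NC\ a simple $\Delta$-regular graph on $2n$ vertices that has no tight set and contains a copy of $G$ minus the edges inside tight sets.
\end{lemma}
\begin{proof}
If $2\le|S|<k$, then $|S|+|\partial S|\ge|S|(k+1-|S|)\ge2(k-1)$. This gives the size bounds. Each vertex of a tight set $S$ has at least $\Delta-\eps k$ neighbors in $S$, so any two have more than $k/2$ common neighbors in $S$. A vertex in $S$ and a vertex outside have at most $|\partial S|$ common neighbors. Hence $S=\{v:|N_G(v)\cap N_G(w)|>k/2\}$ for every $w\in S$, which proves the second claim.

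Take two copies of $G$, and replace the two copies of each edge $uv$ inside a tight set by $u_0v_1$ and $u_1v_0$. The ends of a new edge have no common neighbor, so no tight set of the new graph contains such an edge. A copy of a vertex from an old tight set has at least $\Delta-\eps k$ new edges, so it lies in no tight set. Any tight set of the new graph is connected, and therefore lies in one copy of $G$. It would be a tight set of $G$ that is disjoint from all tight sets of $G$, which is impossible.
\end{proof}

Inside a tight set, short augmenting paths are so abundant that one MIS finds all that we need. Let $A$ and $B$ be disjoint sets of $m$ vertices. An edge is \textit{inner} if it lies within $A$ or within $B$, and \textit{transversal} otherwise.

\begin{lemma}\label{lem:augment}
Let $\theta>0$ be a small constant and $m$ be large. Let $F$ be a set of transversal edges with minimum degree at least $(1-\theta)m$. Consider at most $m$ matchings $M_c$ that are edge-disjoint from each other and from $F$. Each has a set $T_c$ of at most $\theta m$ uncovered vertices, and each vertex is in at most $\theta m$ sets $T_c$. Suppose that one of the following holds for all $c$.
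\begin{enumerate}
\item[(a)] The inner edges of $M_c$ cover all but $\theta m$ vertices, and $|T_c|$ is even.
\item[(b)] The transversal edges of $M_c$ cover all but $\theta m$ vertices, and $|T_c\cap A|=|T_c\cap B|$.
\end{enumerate}
Then, in \NC, one can augment the matchings with distinct edges of $F$ so that the vertices newly covered by $M_c$ are exactly $T_c$. Only inner edges leave the matchings in case (a), and only transversal edges in case (b). Each vertex lies on at most $2\sqrt\theta m$ augmenting paths.
\end{lemma}
\begin{proof}
Split each $T_c$ into pairs, with one vertex from each side in case (b). A \textit{route} for a pair is an $M_c$-augmenting path of length three or five between its vertices, together with a \textit{slot} in $[\sqrt\theta m]$ for each internal vertex. Its new edges must be in $F$, and its matching edges must be of the allowed kind. Two routes conflict if they share an edge of $F$, use the same slot of a vertex, or belong to the same $c$ and share a vertex. Compute an MIS of the conflict graph. Each vertex is on at most $(\theta+\sqrt\theta)m$ chosen routes, so it retains at least $(1-3\sqrt\theta)m$ unused edges of $F$.

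Suppose that a pair $\{u,v\}\subseteq T_c$ has no chosen route. There are at most $\theta m^2/2$ pairs, so at most $2\sqrt\theta m$ vertices have no free slot. At most $3\theta m$ vertices lie on chosen routes of $c$. Call an edge of $M_c$ \textit{usable} if it is of the allowed kind and avoids all these vertices. Usable edges cover all but $O(\sqrt\theta m)$ vertices.

Consider case (b), or case (a) with $u$ and $v$ on the same side. All but $O(\sqrt\theta m)$ vertices $w$ on the side opposite to $u$ lie on a usable edge $ww'$ such that $uw$ and $w'v$ are unused edges of $F$. This gives a route of length three. In the remaining case, first follow an unused edge of $F$ and a usable edge from $u$. This reaches the side of $v$, and we continue as before. Either way we obtain a route with no conflict, contradicting maximality.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $S$ be a tight set. Any proper $k$-coloring of $\partial S$ can be extended to the edges inside $S$ in \NC.
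\end{lemma}
\begin{proof}
\textit{Parities.}
Let $q\le\eps k$ colors appear on $\partial S$. For each color $c$, let $X_c$ be the set of vertices of $S$ that meet an edge of $\partial S$ of color $c$. We use up the loops of $S$ as follows.
\begin{enumerate}
\item If $|S|$ is odd, create a vertex $v^*$ and add it to the $q$ nonempty sets $X_c$.
\item To each $X_c$ of odd size, add a different vertex of $S$ that meets no edge of $\partial S$, and delete the loop of that vertex.
\item If $|S|$ is odd, turn $k-q$ of the remaining loops into edges to $v^*$. This is possible since $|S|\ge k$.
\item Delete the remaining loops in pairs, and distribute their vertices evenly over the sets $X_c$ of $\lceil\eps k\rceil$ further colors.
\end{enumerate}
After the third operation, the degree of each vertex within the set (loop included) and the number of sets $X_c$ containing it add up to $k$. The number of vertices and all $|X_c|$ are even. So an even number of loops remains for the fourth operation.

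We obtain a simple graph $J\supseteq G[S]$ on $2m\ge k$ vertices, each with at most $5\eps m$ non-neighbors. At most $2\eps k+1$ sets $X_c$ are nonempty, and all have even size at most $\eps k+2$. It suffices to partition $J$ into matchings $M_c$ such that $M_c$ misses exactly $X_c$.

\medskip\noindent\textit{Most inner edges.}
Split the vertices into halves $A$ and $B$, and identify each half with $\mathbb Z_m$. Group the inner edges of $J$ into $m$ matchings by the sum of their ends. Each vertex is missed by at most $6\eps m$ of them, so at most $12\sqrt\eps m$ of them miss more than $\sqrt\eps m$ vertices. Give the others distinct colors, including all colors with $X_c\ne\emptyset$. Remove from $M_c$ the edges that meet $X_c$, and let $T_c$ be the set of uncovered vertices outside $X_c$.

Apply Lemma~\ref{lem:augment}(a) with $\theta=2\sqrt\eps$, where $F$ consists of the transversal edges of $J$. This completes these colors. The uncolored part of $J$ is now regular, and its degree equals the number of unused colors. For some constant $\theta_1=O(\eps^{1/4})$, each vertex has at most $\theta_1m$ uncolored inner edges and at least $(1-\theta_1)m$ uncolored transversal edges.

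\medskip\noindent\textit{Remaining inner edges.}
By regularity, $A$ and $B$ contain equally many uncolored edges. On each side, split these edges into at most $2\theta_1m$ matchings using an MIS, and list them matching by matching. Cut both lists wherever a matching ends in either list, and also at all multiples of $\lceil\sqrt{\theta_1}m\rceil$. Joining corresponding segments gives $O(\sqrt{\theta_1}m)$ matchings of size $O(\sqrt{\theta_1}m)$. Each has equally many edges in $A$ and in $B$.

Consider the $m$ shifts $\{(a,a+j):a\in\mathbb Z_m\}\subseteq A\times B$. For at least half of them, all but $2\theta_1m$ pairs are uncolored edges of $J$. Assign a different such shift to each small matching, and add the uncolored edges of the shift that do not meet that matching. Apply Lemma~\ref{lem:augment}(b) with $\theta=O(\sqrt{\theta_1})$, where $F$ consists of the other uncolored transversal edges and each $T_c$ contains all uncovered vertices. This gives edge-disjoint perfect matchings that contain all remaining inner edges. What is left of $J$ is regular and bipartite, so it splits into perfect matchings as well.
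\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $2\Delta$ copies of the input graph, and join the copies of each vertex $v$ by a $(\Delta-\deg(v))$-regular bipartite graph. The result is simple and $\Delta$-regular, has polynomial size, and contains the input. Call it $G$, and let $n$ be its number of vertices. If $\Delta\le(\log2n)^{10^5}$ or $n$ is bounded, we use the algorithm of \cite{KS87}, which has depth $\poly(\Delta,\log n)$ and polynomial work.

Otherwise, build the graph of Lemma~\ref{lem:lift}, which has no tight set. Starting from its initial instance, apply Lemma~\ref{lem:reduce} until the degree is below $\Delta^{0.1}$. This takes $O(1)$ iterations, so $\delta$ remains a positive constant. Lemma~\ref{lem:finish} then gives a $k$-edge coloring of this graph. It induces a proper coloring of all edges of $G$ that are not inside a tight set. The tight sets are disjoint, so we complete the coloring by applying Lemma~\ref{lem:dense} to all of them in parallel.
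\end{proof}

\begin{thebibliography}{DMVZ20}
\small
\bibitem[ABB+26]{ABB26} S.~Assadi, S.~Behnezhad, S.~Bhattacharya, M.~Costa, S.~Solomon, and T.~Zhang. Vizing's theorem in near-linear time. \textit{J. ACM}, 73(3), 2026.
\bibitem[BR91]{BR91} B.~Berger and J.~Rompel. Simulating $(\log^cn)$-wise independence in NC. \textit{J. ACM}, 38(4), 1991.
\bibitem[CGG+26]{CGG26} A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj, and T.~Thierauf. Bipartite matching is in NC. ECCC TR26-100, 2026.
\bibitem[Csa76]{Csa76} L.~Csanky. Fast parallel matrix inversion algorithms. \textit{SIAM J. Comput.}, 5(4), 1976.
\bibitem[DMVZ20]{DMVZ20} D.~Doron, J.~Murtagh, S.~Vadhan, and D.~Zuckerman. Spectral sparsification via bounded-independence sampling. arXiv:2002.11237, 2020.
\bibitem[EK26]{EK26} M.~Elkin and A.~Khuzman. Efficient parallel $(\Delta+1)$-edge-coloring. arXiv:2601.13822, 2026.
\bibitem[FJ20]{FJ20} A.~Ferber and V.~Jain. 1-factorizations of pseudorandom graphs. \textit{Random Structures \& Algorithms}, 57(2), 2020.
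\bibitem[FM26]{FM26} J.~T. Fineman and S.~A. Mohammadi. More efficient parallel $(\Delta+1)$-edge coloring. arXiv:2609.35693, 2026.
\bibitem[GG24]{GG24} M.~Ghaffari and C.~Grunau. Work-efficient parallel derandomization II: Optimal concentrations via bootstrapping. In \textit{STOC}, 2024. arXiv:2311.13771.
\bibitem[GHR95]{GHR95} R.~Greenlaw, H.~J. Hoover, and W.~L. Ruzzo. \textit{Limits to Parallel Computation: P-Completeness Theory}. Oxford University Press, 1995.
\bibitem[GHY26]{GHY26} J.~Giliberti, M.~Hajiaghayi, and C.~Yun. Parallel edge coloring in square-root depth. arXiv:2611.38343, 2026.
\bibitem[GP24]{GP24} J.~Giliberti and Z.~Parsaeian. Massively parallel ruling set made deterministic. In \textit{DISC}, 2024.
\bibitem[Hol81]{Hol81} I.~Holyer. The NP-completeness of edge-coloring. \textit{SIAM J. Comput.}, 10(4), 1981.
\bibitem[KS87]{KS87} H.~J. Karloff and D.~B. Shmoys. Efficient parallel algorithms for edge coloring problems. \textit{J. Algorithms}, 8(1), 1987.
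\bibitem[KUW86]{KUW86} R.~M. Karp, E.~Upfal, and A.~Wigderson. Constructing a perfect matching is in random NC. \textit{Combinatorica}, 6(1), 1986.
\bibitem[LPV81]{LPV81} G.~F. Lev, N.~Pippenger, and L.~G. Valiant. A fast parallel algorithm for routing in permutation networks. \textit{IEEE Trans. Computers}, 30(2), 1981.
\bibitem[LSH96]{LSH96} W.~Liang, X.~Shen, and Q.~Hu. Parallel algorithms for the edge-coloring and edge-coloring update problems. \textit{J. Parallel Distrib. Comput.}, 32(1), 1996.
\bibitem[Lub86]{Lub86} M.~Luby. A simple parallel algorithm for the maximal independent set problem. \textit{SIAM J. Comput.}, 15(4), 1986.
\bibitem[MNN94]{MNN94} R.~Motwani, J.~Naor, and M.~Naor. The probabilistic method yields deterministic parallel algorithms. \textit{J. Comput. Syst. Sci.}, 49(3), 1994.
\bibitem[MRS01]{MRS01} S.~Mahajan, E.~A. Ramos, and K.~V. Subrahmanyam. Solving some discrepancy problems in NC. \textit{Algorithmica}, 29(3), 2001.
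\bibitem[NN93]{NN93} J.~Naor and M.~Naor. Small-bias probability spaces: Efficient constructions and applications. \textit{SIAM J. Comput.}, 22(4), 1993.
\bibitem[O'D14]{OD14} R.~O'Donnell. \textit{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[PR97]{PR97} L.~Perkovi\'c and B.~Reed. Edge coloring regular graphs of high degree. \textit{Discrete Math.}, 165/166, 1997.
\bibitem[SS11]{SS11} D.~A. Spielman and N.~Srivastava. Graph sparsification by effective resistances. \textit{SIAM J. Comput.}, 40(6), 2011.
\bibitem[Tro12]{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \textit{Found. Comput. Math.}, 12(4), 2012.
\bibitem[Viz64]{Viz64} V.~G. Vizing. On an estimate of the chromatic class of a $p$-graph. \textit{Diskret. Analiz}, 3, 1964.
\end{thebibliography}

\end{document}
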